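# Ulam's conjecture in the logistic family: true for almost every parameter, false for some

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Ulam's approximations converge in $L^1$ for Collet–Eckmann interval maps, along arbitrary interval partitions. Hence Ulam's method finds the physical measure of almost every logistic map. We also construct logistic maps with a unique invariant density whose Ulam approximations on uniform grids do not converge in $L^1$.

## 1. Introduction

Let $m$ be Lebesgue measure, and let $L$ be the transfer operator of a nonsingular map $f:[0,1]\to[0,1]$. Given a finite partition into intervals, called cells, let $E$ denote averaging over cells and put $P=EL$. An *Ulam density* is a probability density $\rho$ with $P\rho=\rho$. Its cell masses form a stationary vector of the matrix $m(A\cap f^{-1}B)/m(A)$.

Ulam [U] conjectured that if $f$ has an invariant density, then the Ulam densities for $N$ equal cells converge to it in $L^1$ as $N\to\infty$.

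### Previous results

Li [Li] proved the conjecture for piecewise $C^2$ maps with $\inf|f'|>2$. Blank and Keller [BK] treated all piecewise expanding $C^2$ maps, for cells of comparable size. There are further results for piecewise convex maps [Mi], maps with a neutral fixed point [Mu], sufficiently expanding maps in higher dimension [DZ], and Anosov maps with Markov partitions [F]. Blank [B] gave a counterexample to the variant of the conjecture about SRB measures, which may be singular.

Collet–Eckmann maps are stochastically stable; see Baladi–Viana [BV] and, for the general result, Shen [S]. These theorems concern additive noise or random $C^1$-small perturbations, and do not cover Ulam's discontinuous transition law. I know of no earlier convergence theorem for Ulam's scheme covering Collet–Eckmann maps, and of no smooth counterexample that has an invariant density.

### New results

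Let $f$ be $C^2$, with finite nonempty critical set $\mathcal C$. Put $d(x)=\operatorname{dist}(x,\mathcal C)$ and $D=-\log d$. Our hypotheses are:

* **(N)** Near each $c\in\mathcal C$, $|f'(x)|\asymp|x-c|^{\ell_c-1}$ for some $\ell_c\ge2$. Also $|f''|\le C|f'|/d$. We put $\ell=\max\ell_c$.
* **(CE)** For some $\lambda>0$, $|(f^n)'(f(c))|\ge C^{-1}e^{\lambda n}$ for all $c\in\mathcal C$ and $n\ge0$.
* **(P)** $\int\log|f'|\,d\mu>0$ for every invariant probability $\mu$.

Condition (P) follows from (CE) for the logistic maps $f_a(x)=ax(1-x)$, by [NS] and [R, Main Theorem]. It also follows for smooth topologically exact maps with non-flat critical points and only hyperbolic repelling cycles [R, Corollary A].

**Theorem A.** *Assume (N), (CE) and (P). Let $\rho_k$ be Ulam densities for any interval partitions with mesh tending to zero. Then $(\rho_k)$ is relatively compact in $L^1$, and every limit is an invariant density. If the invariant density $h$ is unique, then $\|\rho_k-h\|_1\to0$.*

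No slow recurrence of the critical orbits is assumed, and the cells need not have comparable sizes.

**Corollary.** *For Lebesgue almost every $a\in(0,4]$, the Ulam approximations of $f_a$ converge weakly to its physical measure, and they converge in $L^1$ if $f_a$ has an invariant density.*

**Theorem B.** *There are $a\in(0,4)$, $b>0$ and $N_n\to\infty$ such that $f_a$ has a unique invariant density $h$, while every Ulam density $\rho$ for $N_n$ equal cells satisfies $\|\rho-h\|_1\ge b$. Thus Ulam's conjecture is false, even for quadratic polynomials.*

### Method and conventions

The starting point is the idea of Araújo and Tahzibi [AT]; see also [Ts, CY]. A noisy system satisfies an entropy formula. Measured on a fixed partition, its entropy survives the zero-noise limit, where it meets Ruelle's inequality.

Section 2 establishes this balance for Ulam's chain. Section 3 uses it to show that no Lyapunov exponent is lost at the critical points. Section 4 converts this into $L^1$ compactness. Section 5 uses these results to build the counterexample.

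Write $\nu=\rho m$. Let $(X_j)$ be the stationary chain in which $X_0$ has law $\nu$ and $X_{j+1}$ is uniform in the cell containing $f(X_j)$. For nonnegative functions $\phi_j$,
$$\mathbb E\prod_{j=0}^n\phi_j(X_j)=\int\phi_nP\big(\phi_{n-1}\cdots P(\phi_0\rho)\big)\,dm. \tag{1}$$
Since $|X_{j+1}-f(X_j)|$ is at most the mesh, weak limits of the measures $\nu$ as the mesh tends to zero are invariant.

## 2. The entropy balance

We first show the mechanism without critical points. The definitions above make sense in any dimension.

**Proposition 1.** *Let $f$ be a $C^1$ local diffeomorphism of a compact connected manifold. Consider finite partitions into arbitrary measurable cells of positive volume, with diameters tending to zero. Every weak limit $\mu$ of Ulam measures satisfies $h_\mu(f)\ge\int\log|\det Df|\,d\mu$.*

For a $C^{1+\alpha}$ expanding map, only the absolutely continuous invariant probability satisfies this inequality. So the Ulam measures converge weakly to it.

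*Proof.* Fix a finite partition $\xi$ with $\mu$-null boundaries such that $f$ is injective on each atom. For $Z\in\xi$, the operator $u\mapsto P(1_Z|\det Df|u)$ has norm at most $1$ on $L^\infty$.

Let $p(\mathbf i)$ be the probability that $X_0,\dots,X_{n-1}$ has $\xi$-itinerary $\mathbf i$, and let $H_n$ be the entropy of $p$. With volume normalized, (1) gives
$$\mathbb E\Big[p(\mathbf i)\prod_{j<n}|\det Df(X_j)|\Big]\le\|\rho\|_\infty .$$
By Jensen's inequality, $n\int\log|\det Df|\,d\nu\le H_n+\log\|\rho\|_\infty$. Subadditivity of $H_n$ then gives $\int\log|\det Df|\,d\nu\le H_n/n$ for every $n$. Pass to the limit $\mu$ with $n$ fixed, and then let $n\to\infty$. ∎

Now let $f$ be as in Theorem A. We need the same balance in exponential form.

**Lemma 2.** *Let $\psi\ge\log|f'|$ be a continuous real function, and put $Qu=P(|f'|e^{-\psi}u)$. For each $\alpha>0$ there is $A$ such that $\|Q^n\|_{L^\infty\to L^\infty}\le Ae^{\alpha n}$ for all $n$ and all sufficiently fine partitions.*

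*Proof.* Let $Z_i$ be the closures of the components of $[0,1]\setminus\mathcal C$. Each operator $u\mapsto P(1_{Z_i}|f'|u)$ has norm at most $1$ on $L^\infty$. If the mesh is at most $\varepsilon$, splitting by itineraries therefore gives
$$\|Q^n\|\le\mathcal Z_n(\varepsilon):=\sum_{i_0,\dots,i_{n-1}}\sup\exp\Big(-\sum_{j<n}\psi(x_j)\Big).$$
The supremum is over sequences with $x_j\in Z_{i_j}$ and $|x_{j+1}-f(x_j)|\le\varepsilon$, and is zero if there are none. By compactness, $\mathcal Z_n(\varepsilon)\to\mathcal Z_n(0)$ as $\varepsilon\to0$.

Apply the variational principle to the compact system of pairs consisting of a point and one of its itineraries. Invariant measures do not charge $\mathcal C$, so projecting to $[0,1]$ preserves their entropy. By Ruelle's inequality and (P),
$$\limsup_n\frac1n\log\mathcal Z_n(0)\le\sup_\mu\Big(h_\mu(f)-\int\psi\,d\mu\Big)\le0 .$$
Choose $n_0$ with $\mathcal Z_{n_0}(0)<e^{\alpha n_0}$. Then $\|Q^{n_0}\|\le e^{\alpha n_0}$ for fine partitions. Since $\|Q\|$ is uniformly bounded, the lemma follows. ∎

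## 3. No loss at the critical points

For a sequence of Ulam measures $\nu_k$, define
$$M(R)=\limsup_k\int_{\{D\ge R\}}D\,d\nu_k,\qquad M=\lim_{R\to\infty}M(R).$$
We will show that $M=0$.

### Averaging does not displace a singularity

For $z\in[0,1]$, $0<\theta<1$ and $u\ge0$, put
$$G_z(J)=|J|\operatorname{diam}(J\cup\{z\})^{-\theta},\qquad \|u\|_{z,\theta}=\sup_J\frac{\int_Ju}{G_z(J)},$$
where $J$ ranges over intervals. Differentiation and integration show that this norm is comparable to $\operatorname{ess\,sup}|x-z|^\theta u(x)$, with constants depending only on $\theta$.

The next lemma is related to the "sharing a drink" inequality [H, G+].

**Lemma 3.**

1. *For every interval partition, $\|Eu\|_{z,\theta}\le\|u\|_{z,\theta}$.*
2. *If $f'(z)\neq0$ and $e^{-\beta}\le|f'|/|f'(z)|\le e^\beta$ on an interval $V\ni z$, then*
$$\|L(1_Vu)\|_{f(z),\theta}\le e^{2\beta}|f'(z)|^{\theta-1}\|u\|_{z,\theta}.$$

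*Proof.* Translate $z$ to $0$. The function $G(x,y)=G_0([x,y])$ equals
$$(y-x)y^{-\theta},\qquad (y-x)^{1-\theta},\qquad (y-x)|x|^{-\theta}$$
on $0\le x\le y$, on $x\le0\le y$ and on $x\le y\le0$, respectively. Each formula is concave in each variable, and the slopes decrease across $0$. So $G$ is separately concave. A nonnegative concave function on a half-line is monotone, so $G_0$ increases under inclusion.

(1) Normalize $\|u\|_{0,\theta}=1$. If $J=[x,y]$ lies in one closed cell $A$, then $\int_JEu\le|J|G_0(A)/|A|\le G_0(J)$.

Otherwise, round $x$ and $y$ independently to random endpoints $X,Y$ of their cells, with means $x,y$. Then $X\le Y$. The primitive of $Eu$ is the linear interpolation of the primitive of $u$, so
$$\int_x^yEu=\mathbb E\int_X^Yu\le\mathbb E\,G(X,Y)\le G(x,y).$$

(2) By monotonicity it suffices to test intervals $f(J)$ with $J\subset V$. The mean value theorem gives $G_z(J)\le e^{2\beta}|f'(z)|^{\theta-1}G_{f(z)}(f(J))$. ∎

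### Bound periods

We use bound periods in the manner of [BC, BLS]. For $c\in\mathcal C$ and a small constant $\gamma>0$, put $c_j=f^j(c)$ and
$$S_{c,r}=\{e^{-r-1}<|x-c|\le e^{-r}\},\qquad V_j=\{|x-c_j|\le\gamma d(c_j)\}.$$
Since $|f'|\le Cd$, condition (CE) gives
$$\sum_{j=1}^pD(c_j)\le Cp. \tag{2}$$
Define the weight $w(x)=\max_{c\in\mathcal C}|x-c|^{\ell_c/\ell-1}$. It is integrable and satisfies $1\le w\le1/d$. Let $\|u\|_w=\|u/w\|_\infty$.

**Lemma 4.** *There are $\gamma,\kappa,C>0$, independent of the partition, with the following property. For large $r$, let $u_1=P(w1_{S_{c,r}})$ and $u_{j+1}=P(1_{V_j}u_j)$. Then $\int u_p\to0$ as $p\to\infty$, and*
$$\|1_{V_p^c}u_p\|_w\le Ce^{-2\kappa(r+p)}\qquad(p\ge1).$$

*Proof.* Put $\theta=1-1/\ell$ and $\Lambda_p=|(f^{p-1})'(c_1)|$, and take $0<\sigma<1/\ell$. On $S_{c,r}$ we have $w/|f'|\asymp|f-c_1|^{-\theta}$ and $|f-c_1|\le Ce^{-r}$. Hence $\|u_1\|_{c_1,\theta+\sigma}\lesssim e^{-\sigma r}$.

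By (N), Lemma 3 applies on each $V_j$ with $\beta=O(\gamma)$. Therefore
$$\|u_p\|_{c_p,\theta+\sigma}\lesssim e^{-\sigma r+C\gamma p}\Lambda_p^{\sigma-1/\ell}. \tag{3}$$

Let $x\notin V_p$, put $t=|x-c_p|$, and let $c'$ be the critical point nearest to $c_p$. Both $|c_p-c'|$ and $|x-c'|$ are $O(t/\gamma)$. So, with constants depending on $\gamma$,
$$|f'(c_p)|^{1/\ell}t^{-\theta}\lesssim t^{\ell_{c'}/\ell-1}\lesssim w(x).$$
Together with (3), this gives
$$u_p(x)\lesssim e^{-\sigma r+C\gamma p}\,\Lambda_{p+1}^{-1/\ell}\,\big(\Lambda_p/d(c_p)\big)^\sigma\,w(x).$$
By (2), $\Lambda_p/d(c_p)\le e^{Cp}$. The constants in the exponents do not depend on $\gamma$ or $\sigma$. Taking both small and using (CE) proves the norm bound. Then (3) also gives $\int u_p\to0$. ∎

**Proposition 5.** *Under the hypotheses of Theorem A, $M=0$.*

*Proof.* Fix $R_1,\alpha>0$ and put $Fu=P(e^{-\ell(D-R_1)^+}u)$. The function $we^{-\ell(D-R_1)^+}/|f'|$ is bounded, say by $e^t$. Thus $Fw$ is uniformly bounded, and $F$ is dominated by the operator $Q$ of Lemma 2 with $\psi=\max(\log|f'|,-t)$. For all fine partitions it follows that
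$$\sum_{n\ge0}e^{-2\alpha n}\|F^n\|_w\le A_1,$$
where $A_1$ depends only on $f$, $R_1$ and $\alpha$.

Take a large integer $R>R_1$. Divide the trajectory into free steps and blocks, starting at time $0$. Suppose the division has reached time $j$.

* If $D(X_j)<R$, make a *free step* and continue at time $j+1$.
* Otherwise $X_j\in S_{c,r}$ for some $c$ and some integer $r\ge R$. Let $p\ge1$ be least with $X_{j+p}\notin V_p$. Make a *block* of type $(c,r,p)$ and continue at time $j+p$.

Blocks are almost surely finite by Lemma 4. Put
$$\Xi_n=\kappa\sum_{\text{blocks starting before }n}(r+p)\;-\;\ell\sum_{\text{free steps }j<n}(D(X_j)-R_1)^+ .$$
The relevant history consists of some number $i$ of blocks, separated by $i+1$ possibly empty runs of free steps. There are at most $n$ free steps in total. Sum over these histories, using (1) and Lemma 4:
$$\mathbb E\,e^{\Xi_n-2\alpha n}\le\|\rho\|_w\,\|w\|_1\sum_{i\ge0}A_1^{i+1}(Ce^{-\kappa R})^i .$$
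The series converges once $R$ exceeds a threshold independent of the partition. By Jensen's inequality, $\limsup_n\mathbb E\,\Xi_n/n\le2\alpha$.

Every visit to $\{D\ge R\}$ lies in a block. By (2), the sum of $D$ over a block is at most $C(r+p)$. Stationarity now gives, with $\kappa'>0$ depending only on $f$,
$$\kappa'\int_{\{D\ge R\}}D\,d\nu\le2\alpha+\ell\int_{\{R_1\le D<R\}}D\,d\nu .$$
In particular $M(R)$ is finite, and hence so is $M(R_1)$. Adding $\ell\int_{\{D\ge R\}}D\,d\nu$ to both sides gives
$$(\kappa'+\ell)M(R)\le2\alpha+\ell M(R_1).$$
Let $R\to\infty$, then $\alpha\to0$, then $R_1\to\infty$. We obtain $(\kappa'+\ell)M\le\ell M$, so $M=0$. ∎

## 4. Compactness in $L^1$

Write $u_I=1_I/|I|$. We represent $\rho$ as a stationary mixture of such densities, in the spirit of the standard families of Chernov and Dolgopyat. For Section 5 we allow the map to vary.

**Proposition 6.** *Let $f_k\to f$ in $C^1$, where all the maps have the same critical set and satisfy (N) uniformly. Let $\rho_k$ be Ulam densities for $f_k$, with mesh tending to zero and $M<\infty$.*

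*There are probabilities $\pi_k$ on the compact space of closed, possibly degenerate, subintervals such that $\rho_k=\int u_I\,d\pi_k(I)$ and the following holds. If $\pi$ is a weak limit of $(\pi_k)$, and $\mu_0$ is its restriction to the one-point intervals, then $\mu_0$ is $f$-invariant and*
$$\int\log|f'|\,d\mu_0\le(\ell+1)M. \tag{4}$$
*If $M=0$ and $f$ satisfies (P), then $(\rho_k)$ is relatively compact in $L^1$.*

*Proof.* Fix $k$, and let $I$ be an interval that is a union of cells. Bisect it repeatedly, stopping at a piece $J$ when $|J|\le\inf_Jd$. The pieces cover $I\setminus\mathcal C$. For $x\in J$, either $J=I$ or $|J|\ge d(x)/4$. Thus $|I|/|J|\le1+4|I|/d(x)$.

Take variations on $\mathbb R$, extending functions by zero. Averaging does not increase variation, so (N) gives, for $x\in J$,
$$\tfrac12\operatorname{Var}(Pu_J)\le\frac{1+C|J|/d(x)}{|J|\,|f_k'(x)|}\le\frac{(1+C|I|/d(x))^2}{|I|\,|f_k'(x)|}. \tag{5}$$
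Decompose the step function $Pu_J$ using the components of its superlevel sets. This writes it as a convex combination
$$Pu_J=\sum_{I'}q_J(I')u_{I'},\qquad \sum_{I'}\frac{q_J(I')}{|I'|}=\tfrac12\operatorname{Var}(Pu_J).$$

The formula $\Pi(I,I')=\sum_J(|J|/|I|)q_J(I')$ defines a finite Markov chain with $Pu_I=\sum_{I'}\Pi(I,I')u_{I'}$. Start from the decomposition of $\rho_k$ into cells and take a Cesàro limit. This gives a stationary law $\pi_k$ representing $\rho_k$.

Under $\Pi$, the interval $I'$ lies within one mesh of $f_k(I)$. In the limit we get a coupling of $\pi$ with itself in which $I'\subset f(I)$. Hence $f_*\mu_0\le\mu_0$. The two masses are equal, so $\mu_0$ is invariant.

Choose $I$ with law $\pi_k$, choose $x$ uniformly in $I$, and put $t=|I|$. Fix $s>0$ and apply stationarity to $\log(1+s/|I|)$. Jensen's inequality and (5) give
$$\mathbb E\,g_{s,k}(x,t)\ge0,\qquad g_{s,k}(x,t)=\log\frac{t+s(1+Ct/d(x))^2/|f_k'(x)|}{t+s}.$$
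Uniformly in $s$ and $k$, we have $-C\le g_{s,k}\le(\ell+1)D+C$. Away from $\mathcal C$, the function $g_{s,k}$ converges uniformly to the corresponding function $g_s$ for $f$.

Since $M<\infty$, $D$ is integrable for the limiting law of $(x,t)$. Truncating near $\mathcal C$ shows that $\mathbb E\,g_s\ge-(\ell+1)M$ for that law. Now $g_s(x,0)=-\log|f'(x)|$, while $g_s(x,t)\to0$ as $s\to0$ if $t>0$. Dominated convergence proves (4).

If $M=0$ and (P) holds, then (4) forces $\mu_0=0$ for every limit $\pi$. So $\limsup_k\pi_k\{|I|\le t\}\to0$ as $t\to0$. The part of $\rho_k$ coming from intervals longer than $t$ has variation at most $2/t$. Helly's theorem gives compactness. ∎

Propositions 5 and 6 prove **Theorem A**.

*Proof of the Corollary.* Almost every $f_a$ either satisfies (CE) or has a hyperbolic attracting cycle [Ly, AM]. A logistic map has at most one invariant density [BL], so Theorem A settles the first case.

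In the second case the basin of the cycle is open and has full measure. Any trapping neighbourhood of the cycle is absorbing for the chain once the mesh is small. The chain reaches it from every cell with positive probability, because a positive-measure set of true orbits does. So all Ulam measures are carried by this neighbourhood. Their limits are invariant and carried by the cycle. ∎

## 5. The counterexample

Let $c=1/2$. Call $a$ *Misiurewicz* if $c$ is non-recurrent and all cycles of $f_a$ are repelling. We use these standard facts; see [Ms, BL, MS].

* There are uncountably many Misiurewicz parameters, and they satisfy (CE). For each, preimages of $c$ are dense and periodic points accumulate at $c$.
* The invariant measure $h_am$ of such a map is ergodic, and its basin has full measure.
* Orbit segments avoiding a fixed neighbourhood of $c$ expand exponentially, uniformly for $a$ near a given Misiurewicz parameter.
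* A non-repelling cycle attracts $c$ (Singer).
* A diffeomorphic branch of an iterate onto an interval has bounded distortion over any fixed middle portion of that interval (Koebe).

Write $\chi(a)=\int\log|f_a'|\,h_a\,dm\in(0,\log4]$.

**Proposition 7.** *Let $a_0$ be a transcendental Misiurewicz parameter. There are transcendental Misiurewicz parameters $a_k\to a_0$ and integers $N_k\to\infty$ such that:*

1. *$h_{a_k}\to h_{a_0}$ in $L^1$;*
2. *for large $k$, every Ulam density $\rho$ of $f_{a_k}$ on $N_k$ equal cells satisfies $\|\rho-h_{a_0}\|_1>\chi(a_0)/40$.*

*Proof of Theorem B from Proposition 7.* For $h=h_a$ we have $h(f_ax)|f_a'(x)|=h(x)+h(1-x)$. An integrable coboundary has mean zero, so
$$\chi(a)=\int h(x)\log\frac{h(x)+h(1-x)}{h(x)}\,dx .$$
The integrand lies between $0$ and $h(1-x)$. Hence this expression is continuous in $h\in L^1$.

Start from a transcendental Misiurewicz parameter $a^{(0)}$, with exponent $\chi_0$, and apply Proposition 7 repeatedly. We obtain parameters $a^{(n)}$ with densities $h_n$, and integers $N_n\to\infty$, such that $\|h_{n+1}-h_n\|_1\le2^{-n}$ and $\chi(a^{(n)})>\chi_0/2$. At $a^{(n+1)}$, every Ulam density on $N_n$ cells is at distance greater than $\chi_0/80$ from $h_n$.

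This last property is open in the parameter, because the Ulam matrix is continuous in $a$. So we can make the choices inside nested compact parameter neighbourhoods on which it persists, with lengths tending to zero. Let $a$ be their common point. Then $h=\lim h_n$ is an invariant density of $f_a$, and it is unique by [BL]. Theorem B follows with $b=\chi_0/100$, after discarding finitely many $n$. ∎

To prove Proposition 7 we create an almost invariant cycle of intervals, as in [J, Th]. True orbits leave it quickly enough that it carries little mass. We then align the grid with the cycle so that Ulam's chain leaves it much more slowly.

Implicit constants below may depend on $a_0$, but not on the quantities $K$ and $q$ introduced in Step 1.

### Step 1. The parameters

Call an interval $(z,1-z)$ *nice* if one endpoint is periodic and the rest of its orbit avoids the closed interval. Nice intervals continue to nearby parameters. Their first-entry and first-return domains map diffeomorphically onto them, except for a domain containing $c$.

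For $f_{a_0}$, choose a nice interval $U_0$ whose closure misses the closure of the postcritical orbit. Its return domains accumulate at $c$. Choose two of them with disjoint closures inside $U_0$. Next choose a smaller nice interval $U$ whose closure misses those two closures. Finally choose a third return domain compactly inside $U$.

Consider the points of the third domain whose successive returns to $U_0$ all lie in the first two. They form a Cantor set. Let $Z$ be this set together with its mirror image. Points of $Z$ never return to $U$, and each has a continuation $z(a)$ determined by its itinerary.

Levin's transversality theorem [Le] gives
$$\sum_{j\ge0}\frac{\partial_af(c_j)}{(f^j)'(c_1)}\ne0\qquad\text{at }a_0 .$$
The partial sums are $\partial_ac_n/(f^{n-1})'(c_1)$. By uniform expansion outside $U$, we get $|\partial_ac_n|\asymp|(f^{n-1})'(c_1)|$ for $a$ near $a_0$ and $n$ large, as long as $c_1,\dots,c_{n-1}\notin U$. The upper bound holds for all such $n$, large or not.

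Consequently $c$ returns to $U$ for parameters arbitrarily near $a_0$, and the first return time $q$ tends to infinity as these parameters approach $a_0$. Let $\Omega$ be a maximal parameter interval with first return time $q$. It is exponentially short in $q$, and $c_q$ crosses $U$ as $a$ crosses $\Omega$. The variation of $c_j$ over $\Omega$ is exponentially small in $q-j$. Hence
$$\Lambda=a|(f^{q-1})'(c_1)|$$
varies by a bounded factor on $\Omega$. Also $\log\Lambda\asymp q$ and $\Lambda\le4^q$.

Let $\varphi=f^{q-1}:Y\to U$ be the first-entry branch with $c_1\in Y$. Put $U'=f^{-1}(Y)$ and $g=f^q|_{U'}$. Uniform expansion gives $|\varphi''|\lesssim|\varphi'|^2$. The same bound holds for each branch $f^{q-j}:f^{j-1}(Y)\to U$.

Use the coordinate $y=\pm\Lambda(x-c)$, with the sign of $\varphi'$. In it, $g$ becomes an even map $G$ with $-G'(y)/y\asymp1$. On bounded sets,
$$G'(y)=-2y\big(1+O(\Lambda^{-1})\big),\qquad G''=O(1).$$
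On a subinterval of $\Omega$, the value $t=G(0)$ runs from $1$ to $3$. There $G$ has a fixed point $-\beta$, continuous in $a$, with $\beta=\frac12(1+\sqrt{1+4t})+O(\Lambda^{-1})$. The number $\eta=t/\beta-1$ runs from below $-0.3$ to above $0.2$.

Call $y/\beta$ the *normalized coordinate*. Let $J$ be the interval $[-1,1]$ in this coordinate, and let $\delta=2\beta/\Lambda$ be its true length. Suppose $\delta^3\le\eta\le\delta$. Then $\beta=2+O(\delta)$, and in the normalized coordinate
$$g(\pm1)=-1,\quad g(0)=1+\eta,\quad g'(x)=-4x(1+O(\delta)),\quad g''=O(1), \tag{6}$$
the last two on bounded sets. The normalized length of $U'$ is $\asymp\delta^{-1/2}$.

The number of iterates of $g$ needed for the critical point to leave $U'$ is
$$\log_4(1/\eta)+\log_2q+O(1). \tag{7}$$
Indeed, the distance $\Delta(x)=\big||x|-1\big|$ starts at $\eta$ and is multiplied by $4(1+O(\Delta+\delta))$ until it reaches $1$. After that it keeps at least doubling, and $|g(x)|\asymp x^2$.

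Fix $K\ge2$ and take $q$ large. By (7), there is a parameter interval on which
$$\eta\asymp(Kq\delta)^2 \tag{8}$$
and at whose ends the exit times differ by at least $2$.

Take $z(a)\in Z$ on the negative side. Let $z_i(a)\uparrow-1$ be its successive preimages under the increasing branch of $g$. If $-z_{i+1}<1+\eta<-z_i$, the exit time is $i+1$ or $i+2$. Therefore $1+\eta=-z_i$ for some $i$ and some parameter in our interval. At that parameter the critical orbit leaves $U'$ at $z(a)$ and never returns to $U$, so the parameter is Misiurewicz.

Different points of $Z$ give different parameters. Since $Z$ is uncountable, we may choose a transcendental one.

### Step 2. The grid

For $1\le j\le q$, let $B_j=f^{j-1}(\varphi^{-1}J)$. Thus $B_q=J$, and $B_j\cap U=\emptyset$ for $j<q$. Let $y_j^\pm$ be the endpoint of $B_j$ that $f^{q-j}$ sends to $\pm1$. We have
$$|B_1|\asymp\delta^2,\qquad 0<c_1-y_1^+\le\eta|B_1|,$$
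and $|B_1|/|B_j|$ decays exponentially in $j$.

Put $\vartheta=K^{-4}$ and $N_*=\vartheta/(\eta|B_1|)$. Choose $n=n(K)$ such that $\sum_{j>n}|B_1|/|B_j|\le\vartheta$.

*Claim.* For fixed $K$, as $a\to a_0$ through the parameters of Step 1, the vectors $(Ny_j^\pm)_{j\le n}$ with integer $N\in[N_*/2,N_*]$ equidistribute modulo $1$.

By Weyl's criterion it suffices to show that $N_*\operatorname{dist}(\alpha,\mathbb Z)\to\infty$ for each fixed nontrivial integer combination $\alpha=\sum_j(k_j^+y_j^++k_j^-y_j^-)$.

The $c_j(a)$ are polynomials in $a$ with rational coefficients and distinct positive degrees. If some $k_j^++k_j^-$ is nonzero, then $\alpha$ tends to the transcendental number $\sum_j(k_j^++k_j^-)c_j(a_0)$, which suffices. Otherwise,
$$\frac{\alpha}{|B_1|}\longrightarrow\sum_jk_j^+\,(f_{a_0}^{j-1})'(c_1(a_0)).$$
These derivatives are also rational polynomials in $a_0$ of distinct degrees, so the limit is nonzero. Since $|B_1|\to0$ and $N_*|B_1|=\vartheta/\eta\to\infty$, the claim follows.

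We may therefore choose $N\in[N_*/2,N_*]$ so that the grid $N^{-1}\mathbb Z$ meets every interval
$$[\,y_j^\pm+\vartheta/N,\ y_j^\pm+2\vartheta/N\,],\qquad j\le n .$$
Put $\varepsilon=1/(N|B_1|)\asymp\eta/\vartheta$. Then
$$\sum_{j\le q}\sum_\pm\frac{\operatorname{dist}(y_j^\pm,N^{-1}\mathbb Z)}{|B_j|}\lesssim\vartheta\varepsilon,\qquad \vartheta\sqrt\varepsilon\asymp\frac{q\delta}{K}. \tag{9}$$
Moreover $c_1-y_1^+\le\vartheta/N$, so
$$\text{some grid point lies in }[\,c_1,\ y_1^++2\vartheta/N\,]. \tag{10}$$

For $K=k$, make these choices with $|a-a_0|<1/k$ and $q\ge K$. This defines $a_k$ and $N_k$. As $k\to\infty$ we have $\varepsilon\to0$ and $q\sqrt\eta\to0$. Since $N\lesssim\delta^{-4}\lesssim4^{4q}$, eventually $\log N<6q$.

### Step 3. The true densities converge

Call a visit $f^n(x)\in U$ an *arrival* unless $n\ge q$ and $f^{n-q}(x)\in U'$.

At an arrival, the component $T$ of $f^{-n}(U)$ containing $x$ maps diffeomorphically onto $U$. Otherwise $c\in f^j(T)$ for some $j<n$, so $c_{n-j}\in U$. Our choice of critical orbit then gives $n-j\ge q$ and $c_{n-j-q}\in U'$. Since $U'$ is a component of $f^{-q}(U)$, this forces $f^{n-q}(T)\subset U'$, a contradiction.

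By Koebe, the part of $f^n_*m$ coming from arrivals has uniformly bounded density on the middle half of $U$, which contains $U'$. Every other visit follows an arrival by iterates of $g$. Taking Cesàro limits, we get on that middle half
$$h_am\lesssim m+\sigma,\qquad\sigma=\sum_{i\ge1}g^i_*\Big(m\big|_{\{x:\ x,\dots,g^{i-1}x\in U'\}}\Big). \tag{11}$$

We estimate $\sigma$ in normalized units. Put $W=[-\frac34,\frac34]$ and $H=\{x\in J:g(x)>1\}$. Then $H\subset W$ and $|H|\asymp\sqrt\eta$.

The set $g^{-1}(J)$ consists of two subintervals of $J$, each mapped diffeomorphically onto $J$. By Koebe, the density of $\sigma$ is comparable to a constant on $W$. A $g$-orbit that visits $H$ starts in $J$ and visits $H$ only once, so $\sigma(H)\le2$. Hence $\sigma$ has density $O(\eta^{-1/2})$ on $W$.

Let $\tau(x)\ge1$ be the first time the $g$-orbit of $x$ enters $W$ or leaves $U'$. On $U'\setminus W$, the map $g$ at least doubles $\Delta$, and it sends $J\setminus W$ into $J$. Therefore
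$$\tau(x)\lesssim1+\log^+\frac1{\Delta(gx)}+q\,1_{\{|gx|>1\}} .$$
Since $|\{\Delta\circ g<t\}|\lesssim\sqrt t$ for $t\le1$, we get $\int_W\tau\lesssim1+q\sqrt\eta\lesssim1$ and $\int_{U'}\tau\lesssim q\delta^{-1/2}$.

The total mass of $\sigma$ is the integral of the exit time from $U'$. Splitting orbits at their visits to $W$ bounds it by
$$\int_{U'}\tau\,dx+\int_W\tau\,d\sigma\lesssim q\delta^{-1/2}+\eta^{-1/2}.$$

Return to true units. Outside $W$ we have $D\lesssim q$, and on $W$ we use the density bound. By (8),
$$\int D\,d\sigma\lesssim q^2\delta^{1/2}+q\delta\eta^{-1/2}\lesssim q^2\delta^{1/2}+K^{-1}\longrightarrow0 .$$
Thus (11) gives $\lim_R\limsup_k\int_{\{D\ge R\}}Dh_{a_k}\,dm=0$.

Apply Theorem A and Proposition 5 to each $f_{a_k}$. They give an auxiliary Ulam density $\rho_k'$, on a partition of mesh below $1/k$, with $\int(1+D)|\rho_k'-h_{a_k}|\,dm<1/k$. This auxiliary sequence has $M=0$. By Proposition 6 and uniqueness of the invariant density, it converges in $L^1$ to $h_{a_0}$. This proves part 1 of Proposition 7.

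### Step 4. Ulam's chain stays in the trap

Now let $P$ be the Ulam operator for $(a_k,N_k)$. For $u\ge0$ supported in $J$, put
$$\mathcal Tu=1_{B_q}P\,1_{B_{q-1}}P\cdots1_{B_1}Pu .$$
We prove that, in true units,
$$\sum_{n\ge0}\int\mathcal T^n1_J\,dm\gtrsim K/q. \tag{12}$$

**Coordinates.** Transport densities near $B_j$ to the normalized coordinate by $f^{q-j}$. Then
$$\mathcal T=1_JE_q\cdots1_JE_1L_g,\qquad E_ju=v_j\bar E_j(u/v_j).$$
Here $L_g$ is the transfer operator of $g$. The function $v_j$ is proportional to the density of the transported Lebesgue measure, and $v_j=1+O(\delta)$ in $C^1([-2,2])$. The operator $\bar E_j$ averages with respect to $v_j\,dx$ over the transported cells. These cells have lengths $\asymp\varepsilon|B_1|/|B_j|$, and the sum of these lengths over $j$ is $O(\varepsilon)$.

**A weighted variation.** Put
$$\zeta=\varepsilon^{3/4},\qquad\omega(x)=\big((1-x^2)^++\zeta\big)^{3/4},\qquad\mathcal V(u)=\int_{\mathbb R}\omega\,|du| .$$
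Note that $\varepsilon/\zeta\to0$ and $\zeta^{3/4}\varepsilon^{-1/2}\to0$. Since $\omega>\frac12$ on $W$,
$$s:=\sup_Wu\le\int u+2\mathcal V(u). \tag{13}$$

Multiplication by $1_J$ does not increase $\mathcal V$ on compactly supported functions, because $\omega$ is constant outside $(-1,1)$. The operator $\bar E_j$ redistributes the measure $du$ to the endpoints of each cell, with nonnegative weights summing to one. Also, $\log\omega$ is $(2/\zeta)$-Lipschitz.

Since $q\delta+\varepsilon/\zeta\to0$, all the operators $1_JE_j$ together increase $\mathcal V$ to at most $(1+o(1))\mathcal V+o(1)\int u$. They increase the supremum by a factor of at most $1+o(1)$.

**The fold.** Let $p=\min(1/|g'|,\varepsilon^{-1/2})$. Split $L_g=L_0+L_1$, where $L_0u(y)=\sum_{g(x)=y}p(x)u(x)$.

The function $L_1u$ has mass $O(s\sqrt\varepsilon)$ and is supported within $O(\varepsilon)$ of $1$, so it meets boundedly many cells of $E_1$. Hence
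$$\sup E_1L_1u\lesssim s\varepsilon^{-1/2},\qquad\mathcal V(E_1L_1u)\lesssim s\zeta^{3/4}\varepsilon^{-1/2}=o(1)s .$$

By (6), $1+g(x)=(2+o(1))(1-x^2)$ and $1-g(x)\le(2+o(1))x^2$ on $J$. So
$$(1-g(x)^2)^+\le(4+o(1))x^2(1-x^2).$$
It follows that
$$\omega(gx)\,p(x)\le\big(2^{-1/2}+o(1)\big)\,\omega(x)\qquad(x\in J).$$
For $|x|\ge\frac12$, use $\omega(gx)\le(1+o(1))(4x^2)^{3/4}\omega(x)$. For $|x|\le\frac12$, use subadditivity of $t^{3/4}$ and $\zeta^{3/4}p=o(1)$.

Next, $|p'|\lesssim x^{-2}$, and $p'=0$ for $|x|\le\sqrt\varepsilon/5$. Also $\omega(gx)\lesssim|x|^{3/2}+\zeta^{3/4}$. Splitting the integral at $|x|=t$, for a small fixed $t$, gives
$$\int\omega(gx)\,|p'(x)|\,u(x)\,dx\le(C\sqrt t+o(1))s+C_t\int u .$$
Finally, the jump of $L_0u$ at $g(0)$ contributes at most $2s\zeta^{3/4}\varepsilon^{-1/2}=o(1)s$ to $\mathcal V$.

Combine these bounds with (13) and fix $t$ small. For large $k$,
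$$\mathcal V(\mathcal Tu)\le0.8\,\mathcal V(u)+C\int u .$$
As $\mathcal T$ does not increase mass, the functions $u_n=\mathcal T^n1_J$ have uniformly bounded $\mathcal V$. By (13) they are uniformly bounded on $W$.

Outside $W$ we have $2/|g'|\le\frac23+o(1)$. Thus $\sup u_{n+1}\le0.8\sup u_n+C\varepsilon^{-1/2}$. So all the $u_n$, and all the intermediate functions after the first averaging, are $O(\varepsilon^{-1/2})$.

**The leak.** Suppose an endpoint of $B_j$ divides a cell into parts of lengths $\alpha_1,\alpha_2$, and a function bounded by $S$ is supported on the inner side. Averaging moves mass at most
$$S\,\frac{\alpha_1\alpha_2}{\alpha_1+\alpha_2}\le S\min(\alpha_1,\alpha_2)$$
outside. This applies at every endpoint except $y_1^+$. There, (10) shows that the support of $E_1L_gu_n$ extends only $O(\vartheta\varepsilon)$ beyond $1$.

By (9), each application of $\mathcal T$ therefore loses normalized mass
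$$O(\varepsilon^{-1/2}\cdot\vartheta\varepsilon)=O(q\delta/K).$$
So at least half the initial mass survives for $\gtrsim K/(q\delta)$ iterations. The true initial mass is $\delta$, which proves (12).

### Step 5. The Ulam densities stay away from $h_{a_0}$

Put $h=h_{a_0}$, $\chi=\chi(a_0)$ and $b=\chi/40$. Suppose that, along a subsequence, there are Ulam densities $\rho_k$ for $(a_k,N_k)$ with $\|\rho_k-h\|_1\le b$.

**First, $M\le6b$.** Fix $R$ large, and take $k$ so large that $\log N>R+1$. Suppose $D(X_0)\ge R$, and put $r=\min(D(X_0),\log N)$. Since $|f'|\le4$, induction gives
$$|X_j-c_j|\le5^je^{-r}\le e^{-R/2-j}\qquad\text{for }1\le j\le r/6 .$$
As $r/6<q$, these points lie in
$$Y_k=\bigcup_{1\le j<q}\{x:|x-c_j|\le e^{-R/2-j}\}.$$
This set has measure at most $2e^{-R/2}$. It misses $\{D\ge R\}$, because $c_j\notin U$ for $1\le j<q$. So the stretches of time following different visits to $\{D\ge R\}$ are disjoint. By stationarity,
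$$\int_{\{D\ge R\}}\Big\lfloor\frac{\min(D,\log N)}6\Big\rfloor\,d\nu_k\le\nu_k(Y_k)\le b+\int_{Y_k}h\,dm .$$
In particular $\nu_k\{D\ge R\}=O(1/R)$. Since $\rho_k$ is constant on cells,
$$\int(D-\log N)^+d\nu_k\lesssim\nu_k\{d\le2/N\}=O(1/R).$$
Letting $k\to\infty$ and then $R\to\infty$ gives $M\le6b$.

**Second, $\rho_k$ is bounded below on a fixed interval.** Apply Proposition 6 with $\ell=2$, passing to a subsequence along which $\pi_k\to\pi$. It gives
$$\int\log|f_{a_0}'|\,d\mu_0\le18b<\chi/2 .$$
Suppose $\pi$ were carried by one-point intervals. Then $\mu_0=\lim\nu_k$ would be within $b$ of $hm$ in total variation. Its ergodic decomposition would give $hm$ weight at least $1-b>\frac12$. By (P), its exponent would exceed $\chi/2$, a contradiction.

So $\pi$ charges nondegenerate intervals. Hence there are an interval $I_0$ and a constant $\gamma_0>0$ with $\rho_k\ge\gamma_0$ on $I_0$ for large $k$.

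**Third, mass enters the trap.** Every interval $I$ contains an interior point that $f_{a_0}^n$ maps locally diffeomorphically to $c$, for some $n\ge1$. Follow a small neighbourhood of that point. Each application of $P$ divides a lower bound by at most $4$, and trims at most one cell from each end of the interval on which it holds. Thus $P^n1_I\ge4^{-n}$ on a fixed neighbourhood of $c$, for large $k$.

Apply this first to $I_0$. We find that $\rho_k$ is bounded below on a fixed neighbourhood $U_1\subset U$ of $c$. Apply it again to $U_1$. We obtain fixed $n_0\ge1$ and $\gamma_1>0$ with
$$P^{n_0}(1_{U_1}\rho_k)\ge\gamma_11_J .$$
Since $B_{q-n_0}$ misses $U_1$,
$$\rho_k\ge P^{n_0}(1_{B_{q-n_0}}\rho_k)+P^{n_0}(1_{U_1}\rho_k)\ge\mathcal T(1_J\rho_k)+\gamma_11_J .$$
Iterating gives $\rho_k\ge\gamma_1\sum_n\mathcal T^n1_J$. On $J$ we have $D\gtrsim q$, so (12) yields
$$\int D\,d\nu_k\gtrsim\gamma_1K\longrightarrow\infty .$$
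This contradicts $M<\infty$. Part 2 of Proposition 7 follows, and Theorem B is proved. ∎
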